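\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\load}{\mathrm{load}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\primal}{\mathrm{primal}}
\newcommand{\dual}{\mathrm{dual}}
\newcommand{\cF}{\mathcal{F}}

\title{Length-Constrained Expander Decomposition:\\ Parallel, Distributed, and Near-Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Length-constrained expander decompositions carry the expander toolbox over to problems in which path lengths matter as well as congestion. Such a decomposition lengthens the edges of a graph at small total cost. Afterwards, every demand between vertices at distance at most $h$ that respects given vertex weights can be routed with congestion $1/\phi$ on paths of length $hs$. Decompositions that lose only polylogarithmic factors are known to exist, but all previous fast algorithms lose $n^{o(1)}$ or $n^{\epsilon}$ factors in quality and in running time.

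We give the first fast algorithm without this loss. It achieves length slack $s=\mathrm{polylog}\,n$, with no slack in cut size or congestion, in $\tO(mh)$ work and $\tO(h)$ span. In the \textsc{Congest} model it takes $\tO(h)$ rounds, which is optimal up to polylogarithmic factors. These bounds are independent of $\phi$ and hold for directed graphs and for vertex capacities. For arbitrarily large polynomial $h$, the same decomposition can be computed sequentially in $m^{1+o(1)}$ time.

The algorithm extends the parallel trimming technique of \cite{CMPS25} to cuts that lengthen edges instead of deleting them.
\end{abstract}

\section{Introduction}

An expander decomposition deletes a small fraction of the edges of a graph so that each remaining component can route any degree-bounded demand with low congestion. The efficient computation of these decompositions is by now well understood. Saranurak and Wang \cite{SW19} compute them in near-linear time with polylogarithmic loss.\footnote{Throughout, $\tO(\cdot)$ hides factors polylogarithmic in $n$. An event holds with high probability if its failure probability can be made $n^{-C}$ for any constant $C$.} Chen, Meierhans, Probst Gutenberg and Saranurak \cite{CMPS25} obtain the same quality in parallel, with $\tO(m/\phi^2)$ work and $\tO(1/\phi^4)$ span, and in $\tO(1/\phi^4)$ distributed rounds.

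Classical expanders control congestion, but they do not respect distances. This is a serious restriction in parallel and distributed computing, where the time to deliver messages depends on both. Haeupler, R\"acke and Ghaffari \cite{HRG22} therefore introduced \emph{length-constrained} expander decompositions. These have since led to progress on universally optimal distributed algorithms \cite{HRG22}, multi-commodity flow \cite{HHLRS24}, dynamic and fault-tolerant distance oracles \cite{HLS24,HLRS26,Lon26}, parallel minimum-cost flow \cite{HJLSW25}, and combinatorial minimum-cost flow \cite{HJS26}.

Their algorithmic theory, however, has not reached the stage that \cite{SW19,CMPS25} reached for classical expanders. Decompositions with polylogarithmic loss exist \cite{HRG22,HHT24,HLSW25}, but the known ways to find them take polynomial time. The fast algorithms \cite{HRG22,HHT24,HJLSW25,HJS26} lose super-polylogarithmic factors in quality and in work for every choice of their parameters. In this article we close this gap.

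\subsection{Our Contribution}

Let $G=(V,E)$ be a directed graph with positive integer lengths $\ell$ and capacities $u$. A \emph{node weighting} is a vector $A\in\mathbb{Z}_{\ge0}^V$, and $|A|$ is its total weight. A demand $D:V\times V\to\R_{\ge0}$ is \emph{$A$-respecting} if every vertex $v$ sends at most $A(v)$ and receives at most $A(v)$. Two vertices are \emph{close} if each is at distance at most $h$ from the other.

\begin{definition}\label{def:ed}
An \emph{$(h,s,\phi)$-decomposition} for $A$ is a function $C:E\to\{0,\frac1{hs},\frac2{hs},\dots,1\}$ such that
\begin{enumerate}[nosep]
\item its size $|C|=\sum_e u(e)C(e)$ is at most $\phi|A|$, and
\item under the lengths $\ell+hs\cdot C$, every $A$-respecting demand supported on close pairs can be routed with congestion at most $1/\phi$ on paths of length at most $hs$.
\end{enumerate}
\end{definition}

The function $C$ is called a \emph{moving cut}, and $s$ is the \emph{length slack}. Earlier work allows an additional \emph{cut slack} factor in the first item and often defines expansion through cuts. Definition~\ref{def:ed} implies that version with cut slack $1$, see Appendix~\ref{sec:other}. As usual, all numerical inputs, including $h$, $\phi$ and $1/\phi$, are at most $\poly(n)$.

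\begin{theorem}[Parallel Decomposition]\label{thm:par}
There is a randomized parallel algorithm that, given a directed $m$-edge graph $G$, a node weighting $A$, an integer $h\ge1$ and $\phi>0$, computes with high probability an $(h,s,\phi)$-decomposition with $s=O(\log^{15}n)$. Its work is $\tO(mh)$ and its span is $\tO(h)$.
\end{theorem}

\begin{theorem}[Distributed Decomposition]\label{thm:dist}
The same decomposition can be computed with high probability in $\tO(h)$ rounds of the \textsc{Congest} model.
\end{theorem}

\begin{theorem}[Arbitrary Lengths]\label{thm:seq}
For every $h\le\poly(n)$, the same decomposition can be computed with high probability in $m^{1+o(1)}$ sequential time.
\end{theorem}

All three theorems also hold for undirected graphs with lengths and capacities on edges and vertices. They are near-optimal in two senses: length slack $\Omega(\log n/\log\log n)$ is necessary in Definition~\ref{def:ed}, and so are $\Omega(h)$ rounds. These statements are proved in Appendix~\ref{sec:other}.

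For comparison, the algorithm of Haeupler, Hershkowitz and Tan \cite{HHT24} for undirected graphs has cut slack $n^{\epsilon}$, length slack $\exp(\poly(1/\epsilon))$, and work $m\cdot n^{\poly(\epsilon)}\poly(h)$. Our theorems make each of these overheads polylogarithmic and make the dependence on $h$ linear. In the setting of \cite{CMPS25}, where routing paths have length $h=\tO(1/\phi)$, our work and span are $\tO(m/\phi)$ and $\tO(1/\phi)$, although the output is a moving cut and not a partition. Appendix~\ref{sec:review} reviews earlier algorithms.

We note two limitations. We do not improve the regime of constant length slack. Also, as in \cite{SW19,CMPS25}, the algorithm computes the decomposition and guarantees that the routings exist. It does not list the paths for a given demand.

\subsection{Our Techniques}

Classical algorithms find a large expander, trim it, and recurse on the rest. The recursion is harmless because it never touches the edges inside the expander. With length constraints this is no longer so. The sets that must be well-connected overlap, and a cut made for one of them lengthens the paths used by the others. Repairing those paths requires new cuts, which cause new damage.

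\paragraph{Making Cuts Small Compared to the Slack.} We use two length scales. Every flow that we compute has average length $O(L)$, and every cut raises lengths by at most $L$. A connection that was established earlier, however, is given up only when its expected length exceeds a threshold of order $\sigma$, where $\sigma/L$ is polylogarithmic. Cuts made on behalf of vertices of total weight $W$ then break connections of weight only $W/\mathrm{polylog}\,n$. The amount of unfinished work decays geometrically, and $O(\log n)$ rounds suffice. Both scales stay fixed over all rounds, so no loss compounds.

\paragraph{Repair with Growing Sinks.} A vertex whose connection breaks tries to route its weight to intact vertices of the same cluster, and then inherits their connections. To keep the congestion from growing exponentially, we borrow the central idea of \cite{CMPS25} and release the sink capacity in $O(\log n)$ equal portions. If the attempt fails, the dual solution identifies a light set that contains the vertex and all cluster members close to it. This set is clustered afresh in the next round.

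\paragraph{Splitting along Potentials.} Earlier fast algorithms route within many clusters at once by using well-separated neighborhood covers, which are one source of their $n^{\epsilon}$ overhead. We instead confine each flow to its own cluster, and we split clusters at a random level of a dual potential. Such a split preserves all short closed walks through a typical vertex, even in directed graphs. The few remaining vertices are passed on to the next round.

\paragraph{A Local Accelerated Flow Algorithm.} Our only flow primitive is a minimum-cost flow problem in which a unit of flow is worth $L$ units of length. We solve it by a single loop of $\tO(L)$ exchanges between neighbors. The loop combines a regularizer in the style of Sherman's area convexity \cite{She17,BSW19,JT23} with optimistic updates \cite{RS13}, and it needs no global normalization.

\subsection{Roadmap}

Section~\ref{sec:repair} gives the main algorithm and proves Theorems~\ref{thm:par} and~\ref{thm:dist} from two lemmas. The flow lemma is proved in Section~\ref{sec:flow}. The other lemma builds clusters by the cut-matching game and is proved in Appendix~\ref{sec:build}. Theorem~\ref{thm:seq} is proved in Appendix~\ref{sec:other}.

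\section{Preliminaries}

\paragraph{Graphs.} The graph has $n$ vertices, $m$ edges, no loops and no isolated vertices. Let $N=\poly(n)$ be an upper bound on $n,m,h,|A|,\phi,1/\phi$ and on all input lengths and capacities. For a vector $z$, we write $z(S)=\sum_{i\in S}z(i)$, $|z|$ for the sum of its entries, and $z_+,z_-\ge0$ for its positive and negative parts. The incidence matrix $B$ satisfies $(By)(e)=y(w)-y(v)$ for $e=(v,w)$, so $B^Tf$ is inflow minus outflow.

The algorithm only ever \emph{raises} lengths, and by integer amounts. Closeness refers to the current lengths, so a pair that is close now was close at all earlier times. For the undirected case, we allow some edges to be paired as \emph{twins} of equal capacity. Every raise of an edge is also applied to its twin.

\paragraph{Flows.} A flow $F$ assigns non-negative values to finitely many walks, which may consist of a single vertex. The total value of walks starting and ending at $v$ is $\Delta_F(v)$ and $\nabla_F(v)$, respectively, and $|F|=|\Delta_F|$. The value passing through $e$, counted with multiplicity, is $\load_F(e)$. To \emph{evaluate} $F$ on $\omega\in\R^E$ and $z\in\R^V$ means to compute, for every $v$,
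\[
\sum_{P \text{ from } v}F(P)\big(\omega(P)+z(\text{last vertex of }P)\big)
\quad\text{and}\quad
\sum_{P \text{ to } v}F(P)\big(\omega(P)+z(\text{first vertex of }P)\big).
\]

\paragraph{Models.} In a \emph{local step}, each vertex exchanges $O(1)$ numbers with each neighbor, regardless of edge direction, and takes sums or minima of what it receives. A local step costs $\tO(m)$ work, $\tO(1)$ span, and $O(1)$ \textsc{Congest} rounds.

We describe all computations over the reals. It suffices to keep $O(\log n)$ bits of each number. Rounding adds $1/\poly(n)$ to each step of the potential arguments in Section~\ref{sec:flow} and Appendix~\ref{sec:build} and to each evaluation of a flow. These errors add up over polynomially many steps and are absorbed by the slack in our constants.

\paragraph{Parameters.} For a large constant $C_0$, we set
\begin{gather*}
J=C_0\lceil\log N\rceil,\qquad T=C_0\lceil\log N\rceil^2,\qquad \eta=\frac1{2^{14}J^2T},\qquad R=J/\eta,\qquad L=256Rh,\\
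\kappa=48JT,\qquad \gamma=640J\kappa RL,\qquad \sigma=10J\gamma,\qquad s=2\sigma/h=O(\log^{15}n).
\end{gather*}
All flows are computed with the scaled capacities $c=u/(2\kappa\phi)$.

\section{The Repair Step}\label{sec:repair}

We certify expansion by connecting each vertex to a common distribution in its cluster.

\begin{definition}[Links and Clusters]
A \emph{route} in $S\subseteq V$ is a walk in $G[S]$ that may also make \emph{jumps} between arbitrary vertices of $S$. Its \emph{cost} is its length plus $\sigma$ for each jump.

An \emph{out-link} (\emph{in-link}) of $v$ is a probability distribution over routes that start (end) at $v$. The other endpoint is the \emph{far end}. The link has \emph{weight} $A(v)$, its \emph{cost} is the expected cost of the route, and its \emph{load} on $e$ is $A(v)$ times the expected number of traversals of $e$.

A \emph{cluster} is a set $S$ with a probability distribution $\pi_S$ on $S$ and a subset of \emph{members}, each of which has an out-link and an in-link in $S$. A link is \emph{mixing} if, for every $z$, its far end equals $z$ with probability at most $1.1\,\pi_S(z)$.
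\end{definition}

\paragraph{Certifying Expansion via Links.} Cheap mixing links are all that we need for routing.

\begin{lemma}\label{lem:route}
Let $v,w$ be members of a cluster. Suppose that the out-link of $v$ and the in-link of $w$ are mixing and have cost at most $\sigma/10$. Then one unit of flow can be sent from $v$ to $w$ on walks of length at most $2\sigma$, such that the flow on each edge is at most twice the expected number of its traversals by the two links together.
\end{lemma}
\begin{proof}
Call a route good if its cost is less than $\sigma$. A good route has no jumps. Let $\alpha(z)$ be the probability that the out-link is good and ends at $z$, and let $\beta(z)$ be the probability that the in-link is good and starts at $z$. By Markov's inequality $|\alpha|,|\beta|\ge0.9$, and by mixing $\max(\alpha,\beta)\le1.1\,\pi_S$. Hence $\sum_z\min(\alpha(z),\beta(z))\ge1.8-1.1\ge1/2$.

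For each $z$, send $\min(\alpha(z),\beta(z))$ units along a random good route of the out-link ending at $z$, followed by a random good route of the in-link starting at $z$. Scaling by a factor of at most $2$ gives a unit flow.
\end{proof}

\subsection{The Algorithm}

The algorithm relies on two subroutines. The first routes flow along short walks and certifies that the unrouted part is far from the free sinks. It is proved in Section~\ref{sec:flow}.

\begin{lemma}[Short Flows]\label{lem:flow}
Let $H$ be a subgraph of $G$ or of its reverse, with positive integer lengths $\ell$. Let $\Delta,\nabla\ge0$ be polynomially bounded source and sink vectors with $|\Delta|\ge1/2$. The algorithm $\textsc{ShortFlow}(H,\Delta,\nabla)$ computes a flow $F$, a potential $y\in[0,1]^{V(H)}$ and a raise $x\in\mathbb{Z}_{\ge0}^{E(H)}$ such that
\begin{enumerate}[label=(\roman*),nosep]
\item $\Delta_F\le\Delta$, $\nabla_F\le\nabla$, $\load_F\le c$ and $\ip{\ell}{\load_F}\le2L|\Delta|$;
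\item $\ip{\Delta-\Delta_F}{y}+\ip{\nabla-\nabla_F}{1-y}\le\eta|\Delta|$;
\item $\ip{\nabla}{1-y}\le2|\Delta|$ and $\ip cx\le2L|\Delta|$;
\item $y(w)-y(v)\le3\,\dist_H(v,w)/L$ for all $v,w$, where distances refer to $\ell+x$.
\end{enumerate}
The algorithm takes $\tO(h)$ local steps in $H$. The flow is given implicitly and can be evaluated in $\tO(h)$ local steps.
\end{lemma}

The second subroutine builds clusters that are good on average. It is proved in Appendix~\ref{sec:build}.

\begin{lemma}[Building Clusters]\label{lem:build}
Let $U$ be a set of vertices of positive weight. The algorithm $\textsc{Build}(U)$ raises lengths and returns a family $\cF$ of disjoint clusters and a set $U'\subseteq U$. The members of $S\in\cF$ are $S\cap U$, and every vertex of $U$ is a member. Moreover,
\begin{enumerate}[nosep]
\item the total raise $x$, including twins, satisfies $\ip cx\le2LR\cdot A(U)$;
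\item $\E[A(U')]\le A(U)/8$, and every closed walk of length at most $2h$ through a vertex $v\in U\setminus U'$ stays in the cluster of $v$;
\item the out-links have total load at most $Tc$, and under the lengths at the start of the call their costs, multiplied by their weights, sum to at most $T(L+4\eta\sigma)A(U)$; the same holds for the in-links;
\item with high probability all links are mixing.
\end{enumerate}
With high probability, the algorithm takes $\tO(h)$ local steps, and so does computing the costs of its links under any later lengths.
\end{lemma}

Algorithm~\ref{alg:main} runs for $J$ rounds. Round $j$ builds a new family of clusters for the set $U_j$ of \emph{pending} vertices. It then inspects the links of all families built so far and tries to replace those that have become too expensive. All repairs of a round use the same frozen lengths $\ell_j$ and the same memberships.

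\begin{algorithm}[H]
\caption{\textsc{Decompose}$(G,A,h,\phi)$}\label{alg:main}
\DontPrintSemicolon
$\ell_0\gets\ell$; \ $U_1\gets\{v:A(v)>0\}$\;
\For{$j=1,\dots,J$}{
  $(\cF_j,U_{j+1})\gets\textsc{Build}(U_j)$\;
  $\ell_j\gets\ell$; call a link \emph{sick} if its cost exceeds $j\gamma$, and \emph{healthy} otherwise\;
  \ForEach{cluster $S$ of $\cF_1,\dots,\cF_j$ that has a sick out-link}{\label{ln:loop}
    $\Delta\gets A$ on members with a sick out-link, $0$ elsewhere\;
    $\nabla\gets A/J$ on members with a healthy out-link, $0$ elsewhere\;
    $(F,y,x)\gets\textsc{ShortFlow}(G[S],\Delta,\nabla)$\;
    add every member $w$ with $y(w)\le1/2$ to $U_{j+1}$\;\label{ln:pend}
    \ForEach{member $v$ with a sick out-link}{
      \lIf{$y(v)\le1/4$}{schedule $v$ for eviction from $S$}
      \ElseIf{$\Delta_F(v)\ge A(v)/2$}{
        replace the out-link of $v$ by a random walk of $F$ starting at $v$, followed by the out-link of its endpoint\;
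      }
    }
  }
  repeat the loop of Line~\ref{ln:loop} for in-links, in the reversed graph\;
  add all raises $x$ to $\ell$; evicted vertices lose their membership and links in that cluster\;
}
\Return $C=\min\{1,(\ell-\ell_0)/(hs)\}$\;
\end{algorithm}

Here a random walk of $F$ starting at $v$ is a walk $P$ chosen with probability $F(P)/\Delta_F(v)$. Let $X_j$ be the total weight of the sick links in round $j$, and let $Y_j=A(U_j)$. A vertex has at most $2J$ links, so $X_j\le2J|A|$ and $Y_j\le|A|$. By Lemma~\ref{lem:flow}(iii), and allowing a factor $2$ for twins,
\begin{equation}\label{eq:raise}
\text{the total raise $x$ from the repairs of round $j$ satisfies } \ip cx\le4LX_j .
\end{equation}

\subsection{Correctness}

A cluster $S$ \emph{covers} a pair $\{v,w\}$ if both vertices are members and every closed walk of length at most $2h$ through $v$ and $w$ stays in $S$.

\begin{claim}\label{clm:cover}
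For $j=1,\dots,J+1$, after $j-1$ rounds every close pair of distinct vertices of positive weight is contained in $U_j$ or covered by a cluster.
\end{claim}
\begin{proof}
This is clear for $j=1$. Consider a pair $\{v,w\}$ that is close after round $j$, and hence was close throughout that round.

Suppose first that it lies in $U_j$. If $\textsc{Build}$ puts both vertices into $U'$, then the pair lies in $U_{j+1}$. Otherwise, say $v\notin U'$. There is a closed walk of length at most $2h$ through $v$ and $w$, so by Lemma~\ref{lem:build}(2) the new cluster of $v$ contains $w$ and covers the pair.

It remains to treat a pair that is covered by some $S$ when the repairs begin. Raising lengths does not affect this, so the pair stays covered unless one vertex, say $v$, is evicted from $S$. In that case $y(v)\le1/4$ in the corresponding flow computation. After the raises, shortest paths from $v$ to $w$ and back have length at most $h$, and they lie in $S$ because the pair was covered. Whichever direction the computation used, Lemma~\ref{lem:flow}(iv) gives $y(w)\le1/4+3h/L\le1/2$. So Line~\ref{ln:pend} adds both vertices to $U_{j+1}$.
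\end{proof}

\begin{claim}\label{clm:load}
At all times, the total load of all links is at most $\kappa c$. With high probability all links are mixing.
\end{claim}
\begin{proof}
Fix a family and a direction, and let $\lambda\in\R^E$ be the total load of these links before the repairs of some round. A replaced link has $A(v)\le2\Delta_F(v)$. The new walks therefore add load at most $2\,\load_F\le2c$, since the clusters of a family are disjoint. The link of a healthy member $w$ is inherited with total weight at most $2\nabla_F(w)\le2A(w)/J$. So the new load is at most $(1+2/J)\lambda+2c$.

Starting from $Tc$, after at most $J$ rounds the load is at most $e^2(T+2J)c\le24Tc$. Summing over $J$ families and two directions gives $\kappa c$.

The far end of a replaced link is distributed as a mixture of far ends of other links of the same cluster. So replacement preserves mixing.
\end{proof}

\begin{claim}\label{clm:size}
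The final lengths satisfy $\ip{u}{\ell-\ell_0}\le\gamma\phi|A|$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:build}(1), by \eqref{eq:raise}, and since $J\le R$,
\[
\ip{u}{\ell-\ell_0}\le2\kappa\phi\sum_{j\le J}(4LX_j+2LRY_j)\le2\kappa\phi J(8JL+2RL)|A|\le\gamma\phi|A|.\qedhere
\]
\end{proof}

\subsection{Runtime}

We first show that the damage caused by one round is much smaller than the weight it deals with.

\begin{claim}\label{clm:damage}
For $j<J$, we have $X_{j+1}\le\frac18X_j+\frac1{80J}Y_{j+1}$.
\end{claim}
\begin{proof}
Call a sick link of round $j$ \emph{stuck} if it is neither replaced nor removed by an eviction. Its owner has $y(v)>1/4$ and $\Delta(v)-\Delta_F(v)>A(v)/2$. By Lemma~\ref{lem:flow}(ii), the stuck links have total weight at most $8\eta X_j$.

Consider any other link that exists when $\ell_{j+1}$ is frozen. Under $\ell_j$, its cost is at most $j\gamma$ plus a \emph{surplus}, defined as follows.
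\begin{itemize}[nosep]
\item A link that was healthy in round $j$ has surplus $0$.
\item A replaced link continues along healthy links, so we take the expected length of its new walk as its surplus. By Lemma~\ref{lem:flow}(i) and $A(v)\le2\Delta_F(v)$, the weighted sum of these surpluses is at most $4LX_j$.
\item For a link of $\cF_{j+1}$, the surplus is its entire cost. By Lemma~\ref{lem:build}(3), the weighted sum is at most $2T(L+4\eta\sigma)Y_{j+1}$.
\end{itemize}
Passing from $\ell_j$ to $\ell_{j+1}$ increases the weighted sum of all costs by at most
\[
\kappa\ip{c}{\ell_{j+1}-\ell_j}\le\kappa\,(4LX_j+2LRY_{j+1}),
\]
by Claim~\ref{clm:load}, by \eqref{eq:raise} and by Lemma~\ref{lem:build}(1).

A link that is not stuck can be sick in round $j+1$ only if its surplus and its increase add up to more than $\gamma$. Using $\sigma=10J\gamma$, we conclude that
\[
X_{j+1}\le\Big(8\eta+\frac{8\kappa L}{\gamma}\Big)X_j+\Big(\frac{4\kappa RL}{\gamma}+80JT\eta\Big)Y_{j+1}.
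\]
The first bracket is at most $1/8$, and each term in the second is at most $1/(160J)$.
\end{proof}

\begin{claim}\label{clm:done}
With high probability, $X_J=Y_J=0$.
\end{claim}
\begin{proof}
Consider one execution of Line~\ref{ln:pend}. The sick members that it adds have weight at most $|\Delta|$. By Lemma~\ref{lem:flow}(iii), $\nabla(\{y\le1/2\})\le4|\Delta|$, so the healthy members that it adds have weight at most $4J|\Delta|$. Together with Lemma~\ref{lem:build}(2), this gives
\[
\E[Y_{j+1}]\le\tfrac18\E[Y_j]+5J\,\E[X_j].
\]
Let $Z_j=Y_j+20JX_j$. By Claim~\ref{clm:damage},
\[
\E[Z_{j+1}]\le\tfrac54\E[Y_{j+1}]+\tfrac52J\,\E[X_j]\le\tfrac5{32}\E[Y_j]+\tfrac{35}4J\,\E[X_j]\le\tfrac12\E[Z_j].
\]
Since $Z_1\le\poly(n)$ and $Z_J$ is a non-negative integer, Markov's inequality proves the claim.
\end{proof}

\begin{claim}\label{clm:time}
With high probability, Algorithm~\ref{alg:main} takes $\tO(h)$ local steps.
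\end{claim}
\begin{proof}
We process the families one after another, and the disjoint clusters of one family simultaneously. A round then consists of one call to $\textsc{Build}$, at most $2J$ batches of calls to $\textsc{ShortFlow}$, and the computation of costs.

For the costs, we store all repair flows. Lemma~\ref{lem:build} gives the current costs of the original links of a family. Given the current costs $z$ of the links as they were before the repairs of round $i$, one evaluation of that round's repair flow on $(\ell,z)$ gives the current costs of the links it created. So $J$ evaluations per family and direction suffice.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:par} and~\ref{thm:dist}}

The work, span and round bounds follow from Claim~\ref{clm:time}. Claim~\ref{clm:size} gives $|C|\le\phi|A|$, because $hs\ge\gamma$.

For the routing property, assume that the events of Claims~\ref{clm:load} and~\ref{clm:done} hold. Then round $J$ changes no lengths and leaves $U_{J+1}$ empty. So all links are mixing and have cost at most $J\gamma=\sigma/10$ under the final lengths. By Claim~\ref{clm:cover}, every close pair of distinct vertices of positive weight is covered.

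Let $D$ be an $A$-respecting demand on close pairs. Route each $D(v,w)$ by Lemma~\ref{lem:route} in a cluster that covers the pair. A link of $v$ is used for at most $A(v)$ units of demand. By Claim~\ref{clm:load}, the resulting load is at most $2\kappa c=u/\phi$. All walks have length at most $2\sigma=hs$, and removing cycles turns them into paths.

Finally, $C$ caps every raise at $hs$. A capped edge still has length more than $h$, so capping creates no new close pairs, and it can only shorten the routing paths. \qed

\section{Parallel Short Flows}\label{sec:flow}

We now prove Lemma~\ref{lem:flow}. Edges with $\ell(e)>L$ satisfy (iv) automatically, so we ignore them. Let $\epsilon=\eta/4$, let $p=\ell/L\in[1/L,1]^E$, and let $b=\Delta-\nabla$. For $0\le f\le c$ with excess $g=b+B^Tf$, and for $y\in[0,1]^V$, define
\begin{align*}
\primal(f)&=|\Delta|-|g_+|-\ip pf=|\nabla|-|g_-|-\ip pf,\\
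\dual(y)&=\ip\Delta y+\ip\nabla{1-y}+\ip{c}{(By-(1+\epsilon)p)_+}.
\end{align*}
The factor $1+\epsilon$ in the dual pays for the regularization. It is the reason why the error below is proportional to $|\Delta|$ and not to the total capacity.

\paragraph{Algorithm Description.} Let $K=50$ and $\tau=1/(2N)$. For each edge, let $\psi_e$ be the convex function with
\[
\psi_e'(a)=\min\{c(e),\tau e^{a/K}\},\qquad \psi_e(-\infty)=0.
\]
We apply these functions coordinate-wise. They satisfy $\psi_e''\le\psi_e'/K$ almost everywhere and $\psi_e(0)\le K\tau$. Since $c\le N^2$, they also satisfy $\psi_e(a)\ge c(e)(a-K\ln(2N^3))_+$. For an edge $e=(v,w)$, put $q(y)(e)=y(v)^2+y(w)^2$. Let $\Gamma=3+K\ln(2N^3)$ and $I=\lceil L\Gamma/\epsilon\rceil$.

\begin{algorithm}[H]
\caption{\textsc{PrimalDual}$(H,\Delta,\nabla)$}\label{alg:flow}
\DontPrintSemicolon
$y^0\gets0$; \ $r^0\gets0$; \ $a^0\gets\hat a^0\gets0$; \ $f^0\gets\psi'(0)$\;
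\For{$t=1,\dots,I$}{
  $\hat a^t\gets a^{t-1}+By^{t-1}-p$; \ $f^t\gets\psi'(\hat a^t)$\;
  $r^t\gets r^{t-1}+b+B^Tf^t$\;
  $y^t\gets$ a minimizer over $[0,1]^V$ of $Q_t(y):=\ip{r^t}{y}+\frac12\ip{f^t}{q(y)}$\;
  $a^t\gets a^{t-1}+By^t-p-\frac12\big(q(y^t)-q(y^{t-1})\big)$\;
}
\Return $f=\frac1I\sum_{t=1}^If^t$ and $y=\frac1I\sum_{t=1}^Iy^t$\;
\end{algorithm}

The function $Q_t$ is a sum of one-variable quadratics, one for each vertex. So each iteration takes $O(1)$ local steps, and there are $I=\tO(h)$ iterations.

\paragraph{Proof of Lemma~\ref{lem:flow}.} We first bound the duality gap.

\begin{claim}[Convergence]\label{clm:gap}
Algorithm~\ref{alg:flow} returns $f,y$ with $\dual(y)\le\primal(f)+\epsilon|\Delta|$.
\end{claim}
\begin{proof}
Write $q^t=q(y^t)$. For $e=(v,w)$, let
\[
\xi^t(e)=|y^t(v)-y^{t-1}(v)|+|y^t(w)-y^{t-1}(w)|\le2,
\]
and let $\xi^0=0$. Then $|q^t-q^{t-1}|\le2\xi^t$, $|a^t-\hat a^t|\le2\xi^t$ and $|\hat a^t-a^{t-1}|\le2$, coordinate-wise. We track the potential
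\[
\Psi_t=\sum_e\psi_e(a^t(e))-Q_t(y^t)+\tfrac12\ip{f^t}{q^t}.
\]

\emph{The vertices.} The point $y^{t-1}$ minimizes the quadratic $Q_{t-1}$ over the box, where $Q_0$ is defined by the same formula. Therefore $Q_{t-1}(y^t)\ge Q_{t-1}(y^{t-1})+\frac14\ip{f^{t-1}}{(\xi^t)^2}$, and
\begin{equation}\label{eq:vertex}
Q_t(y^t)-Q_{t-1}(y^{t-1})\ge\ip b{y^t}+\ip{f^t}{By^t}+\tfrac12\ip{f^t-f^{t-1}}{q^t}+\tfrac14\ip{f^{t-1}}{(\xi^t)^2}.
\end{equation}

\emph{The edges.} Fix an edge and drop it from the notation. Let $\theta=f^{t-1}$ and $\tilde f=\psi'(a^{t-1})$. The points $a^{t-1},\hat a^t,a^t$ are within distance $10$ of $\hat a^{t-1}$. Between these four points we therefore have $\psi'\le2\theta$ and $\psi''\le M:=2\theta/K$. Expanding around $\hat a^t$ gives
\begin{align*}
\psi(a^t)&\le\psi(\hat a^t)+f^t(a^t-\hat a^t)+\tfrac M2(2\xi^t)^2,\\
\psi(a^{t-1})&\ge\psi(\hat a^t)+f^t(a^{t-1}-\hat a^t)+\tfrac1{2M}(f^t-\tilde f)^2,
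\end{align*}
where the second line uses that $\psi'$ is monotone and $M$-Lipschitz. Subtracting,
\begin{equation}\label{eq:edge}
\psi(a^t)-\psi(a^{t-1})\le f^t\big(By^t-p-\tfrac12(q^t-q^{t-1})\big)+\tfrac{4\theta}K(\xi^t)^2-\tfrac K{4\theta}(f^t-\tilde f)^2 .
\end{equation}

\emph{The cross term.} When we combine \eqref{eq:vertex} and \eqref{eq:edge} to bound $\Psi_t-\Psi_{t-1}$, the terms $\ip{f^t}{By^t}$ cancel. The terms containing $q$ add up to $-\frac12\ip{f^t-f^{t-1}}{q^t-q^{t-1}}$. Since $|\tilde f-f^{t-1}|\le2M\xi^{t-1}$, one edge contributes to this at most
\[
\xi^t|f^t-\tilde f|+\tfrac{4\theta}K\xi^t\xi^{t-1}\le\tfrac K{4\theta}(f^t-\tilde f)^2+\tfrac{3\theta}K(\xi^t)^2+\tfrac{2\theta}K(\xi^{t-1})^2 .
\]
Put $\rho_t=\ip{f^{t-1}}{(\xi^t)^2}$ and $\rho_0=0$. Using $f^{t-1}\le2f^{t-2}$ for $t\ge2$, we obtain
\[
\Psi_t-\Psi_{t-1}\le-\ip b{y^t}-\ip p{f^t}+\Big(\frac7K-\frac14\Big)\rho_t+\frac4K\rho_{t-1}.
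\]
As $11/K<1/4$, summing over $t$ gives
\begin{equation}\label{eq:sum}
\Psi_I+I\ip by+I\ip pf\le\Psi_0\le K\tau m\le K|\Delta| .
\end{equation}

\emph{The final potential.} We have $r^I=Ig$, where $g$ is the excess of $f$. Evaluating $Q_I$ at the indicator vector of $\{g<0\}$ shows $Q_I(y^I)\le-I|g_-|+|f^I|$. On every edge, $f^I\le2\psi'(a^I-2)\le\psi(a^I)-\psi(a^I-2)$. Hence
\[
\Psi_I\ge\sum_e\psi_e(a^I(e)-2)+I|g_-|.
\]
The updates of $a$ telescope to $a^I=I(By-p)-\frac12q^I\ge I(By-p)-1$. Since $\Gamma/I\le\epsilon/L\le\epsilon p$, the lower bound on $\psi_e$ yields
\[
\Psi_I\ge I\ip{c}{(By-(1+\epsilon)p)_+}+I|g_-|.
\]
We insert this into \eqref{eq:sum}, divide by $I\ge K/\epsilon$, and add $|\nabla|$ to both sides. This is the claimed inequality.
\end{proof}

\begin{claim}[Correctness]\label{clm:extract}
Any $f,y$ as in Claim~\ref{clm:gap} yield $F$ and $x$ with the properties in Lemma~\ref{lem:flow}.
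\end{claim}
\begin{proof}
All terms of $\dual(y)$ are non-negative, and $\primal(f)\le|\Delta|-\ip pf$. So $\dual(y)\le2|\Delta|$ and $\ip pf\le2|\Delta|$. In particular $|f|\le\ip\ell f\le2L|\Delta|$.

\emph{The raise.} Set $x=\lfloor(L\cdot By-2\ell)_+\rfloor$. The bound on $\dual(y)$ gives (iii). On every edge, $L\cdot By\le2\ell+x+1\le3(\ell+x)$, which gives (iv).

\emph{The flow.} Let $\mathrm{in}(v)$ and $\mathrm{out}(v)$ be the flow of $f$ into and out of $v$, and let
\[
\mu(v)=\max\{\Delta(v)+\mathrm{in}(v),\ \nabla(v)+\mathrm{out}(v)\}.
\]
Release mass $\Delta$ and let it move at random. At $v$, it stops with probability $\nabla(v)/\mu(v)$, follows an outgoing edge $e$ with probability $f(e)/\mu(v)$, and is lost with the remaining probability $g_+(v)/\mu(v)$.

By induction on the number of steps, the total mass of visits to $v$ is at most $\Delta(v)+\mathrm{in}(v)\le\mu(v)$. So at most $f(e)$ crosses $e$, at most $\nabla(v)$ stops at $v$, and at most $|g_+|$ is lost. Let $F$ consist of the trajectories that stop after at most $\lceil2L/\epsilon\rceil$ edges. Then (i) holds. The longer trajectories have mass at most $\epsilon|f|/(2L)\le\epsilon|\Delta|$, so
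\[
|F|\ge|\Delta|-|g_+|-\epsilon|\Delta|,\quad\text{that is,}\quad \primal(f)\le|F|-\ip pf+\epsilon|\Delta| .
\]
Since $\load_F\le f\le c$ and $\ip{\load_F}{By}=\ip{\nabla_F}y-\ip{\Delta_F}y$, we also have
\[
\dual(y)\ge\ip{\Delta-\Delta_F}y+\ip{\nabla-\nabla_F}{1-y}+|F|-(1+\epsilon)\ip pf .
\]
Comparing the two displays through Claim~\ref{clm:gap} bounds the left side of (ii) by $2\epsilon|\Delta|+\epsilon\ip pf\le\eta|\Delta|$.

\emph{Evaluation.} The flow $F$ is a Markov chain with $\tO(h)$ steps. To evaluate it, we run the chain forward or backward and keep two numbers at each vertex: a mass, and that mass multiplied by its average accumulated value. This takes $\tO(h)$ local steps.
\end{proof}

Claims~\ref{clm:gap} and~\ref{clm:extract} together prove Lemma~\ref{lem:flow}. \qed

\appendix

\section{Proof of Lemma~\ref{lem:build}}\label{sec:build}

\subsection{Clusters by Recursing on Balanced Potentials}

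To sum values over a cluster quickly, we use the low-diameter partition of Miller, Peng and Xu.

\begin{lemma}[\cite{MPX13,MPVX15}]\label{lem:mpx}
Given an unweighted undirected graph on at most $N$ vertices and $\beta\in(0,1)$, one can compute a random partition of its vertices with the following properties. Every fixed ball of radius $r$ meets more than one part with probability at most $2\beta r$. With high probability, the computation takes $O(\beta^{-1}\log N)$ local steps and provides each part with a spanning tree of depth $O(\beta^{-1}\log N)$.
\end{lemma}

The next lemma is proved in Appendix~\ref{sec:game}.

\begin{lemma}[Links or a Balanced Potential]\label{lem:game}
Let $S$ be a set with a spanning tree of depth $\tO(h)$, let $a$ be the restriction of $A$ to $U\cap S$, and let $W=|a|>0$. In $\tO(h)$ local steps we can compute one of the following.
\begin{enumerate}[label=(\alph*),nosep]
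\item Links in $S$ for all vertices of $U\cap S$. In each direction, their load is at most $Tc$ and their weighted cost is at most $T(L+4\eta\sigma)W$. Their costs under any lengths can be computed in $\tO(h)$ local steps.
\item A raise $x$ with $\ip cx\le LW$, and a potential $y\in[0,1]^S$ that satisfies Lemma~\ref{lem:flow}(iv) in $G[S]$, such that $\{y\le1/4\}$ and $\{y\ge3/4\}$ each have $a$-weight at least $2\eta W$.
\end{enumerate}
With high probability, either (b) occurs or all links are mixing for $\pi_S=a/W$.
\end{lemma}

\begin{algorithm}[H]
\caption{\textsc{Build}$(U)$}
\DontPrintSemicolon
$\cF\gets\emptyset$; \ $U'\gets\emptyset$; \ make $V$ active\;
\While{there are active sets}{
  \ForEach{active set $S_0$, in parallel}{
    deactivate $S_0$ and partition the undirected graph underlying $G[S_0]$ by Lemma~\ref{lem:mpx} with $\beta=1/L$\;
    add to $U'$ each $v\in U\cap S_0$ whose $2h$-hop ball in this graph meets two parts\;
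    \ForEach{part $S$ that meets $U$, in parallel}{
      apply Lemma~\ref{lem:game} to $S$\;
      \lIf{the outcome is (a)}{add $S$ to $\cF$}
      \Else{
        apply the raise $x$ and pick $\theta\in[1/4,3/4)$ uniformly at random\;
        add to $U'$ each $v\in U\cap S$ with $|y(v)-\theta|\le6h/L$\;
        make $\{y\le\theta\}$ and $\{y>\theta\}$ active\;
      }
    }
  }
}
\Return $(\cF,U')$\;
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:build}]
Both sides of a split have positive weight in $U$, and each has at most a $1-2\eta$ fraction of the weight of $S$. Weights are integers and $N(1-2\eta)^R<1$, so the loop has at most $R$ iterations. The sets of one iteration are disjoint. This gives the running time, where the vertices with a cut ball are found by a $2h$-step breadth-first search from the edges between parts. It also gives item~1, since each iteration contributes at most $2L\cdot A(U)$, including twins. Items~3 and~4 follow from Lemma~\ref{lem:game} and a union bound, because the clusters are disjoint and lengths only grow.

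For item~2, a vertex joins $U'$ in one iteration with probability at most $4h/L+24h/L$. Over all iterations, the probability is at most $28Rh/L\le1/8$.

Now let $v\in U\setminus U'$, and let $P$ be a closed walk through $v$ whose length at the end of the call is at most $2h$. We show by induction that $P$ stays in the current set of $v$. It has at most $2h$ edges, so it survives the low-diameter partition. If the part of $v$ is then split, every vertex $z$ on $P$ satisfies $|y(z)-y(v)|\le6h/L$, by Lemma~\ref{lem:flow}(iv) applied in both directions. So $z$ is on the same side of $\theta$ as $v$.
\end{proof}

\subsection{Implementing the Cut-Matching Game}\label{sec:game}

We prove Lemma~\ref{lem:game} by the cut-matching game of \cite{KRV09}, with matchings in both directions as in \cite{Lou10}. Jumps play the role of the fake edges used, for example, in \cite{CGL20}.

\paragraph{The Game.} We construct measures $\Pi_1,\dots,\Pi_T$ on routes, whose first vertices and last vertices both have marginal $a$. They define a random trajectory. It starts at a vertex drawn from $\pi=a/W$. In step $t$ it stays put with probability $1/2$, and otherwise it follows a route of $\Pi_t$ conditioned to start at the current vertex. Its position has distribution $\pi$ at all times.

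Let $\pi_t^v$ be the distribution of the starting vertex, given that the position after $t$ steps is $v$. If $\Pi_t(w,v)$ denotes the measure of the routes from $w$ to $v$, then
\begin{equation}\label{eq:walk}
a(v)\pi_t^v=\tfrac12a(v)\pi_{t-1}^v+\tfrac12\sum_w\Pi_t(w,v)\pi_{t-1}^w .
\end{equation}

To construct $\Pi_t$, draw $r\in\{-1,1\}^S$ uniformly and compute $z(v)=\ip r{\pi^v_{t-1}}$ by \eqref{eq:walk}. Let $\mu$ be an $a$-weighted median of $z$. Write $a=a^-+a^+$ with $|a^-|=|a^+|=W/2$, where $a^-$ is supported on $\{z\le\mu\}$ and $a^+$ on $\{z\ge\mu\}$. Call $\textsc{ShortFlow}$ in $G[S]$ with $(\Delta,\nabla)=(a^-,a^+)$ and with $(\Delta,\nabla)=(a^+,a^-)$.

Suppose that one of the calls leaves $\delta=|\Delta-\Delta_F|=|\nabla-\nabla_F|\ge4\eta W$ unrouted. By Lemma~\ref{lem:flow}(ii), at most $2\eta W$ of $\Delta-\Delta_F$ lies in $\{y>1/4\}$, and at most $2\eta W$ of $\nabla-\nabla_F$ lies in $\{y<3/4\}$. So $x$ and $y$ form outcome (b), and we stop.

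Otherwise, we complete each of the two flows with $\delta>0$ by jumps, putting measure $(\Delta-\Delta_F)(w)\cdot(\nabla-\nabla_F)(v)/\delta$ on the jump from $w$ to $v$. The sum of the two completed flows is $\Pi_t$. After $T$ steps, the out-link (in-link) of $v$ is the trajectory conditioned to start (end) at $v$.

\paragraph{Load, Cost and Time.} Each $\Pi_t$ has load at most $2c$, total length at most $2LW$, and jumps of total measure at most $8\eta W$. The trajectory uses it with probability $1/2$. In each direction, the links weighted by $a$ add up to $W$ times the law of the trajectory. This gives the bounds in (a).

Computing $z$, or the costs of all links in one direction, takes one pass over the steps. Each step needs two flow evaluations and $O(1)$ sums over $S$ for the jumps. The median is found by binary search with $O(\log n)$ such sums. Each sum takes $\tO(h)$ local steps on the spanning tree.

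\paragraph{Mixing.} For the analysis only, continue a stopped game with measures that consist of jumps between $a^-$ and $a^+$. Let $\Phi_t=\sum_va(v)\|\pi^v_t-\pi\|_2^2$, so that $\Phi_0\le2W$. By \eqref{eq:walk}, Jensen's inequality and the parallelogram law,
\[
\Phi_t\le\Phi_{t-1}-\tfrac14\sum_{w,v}\Pi_t(w,v)\,\|\pi^w_{t-1}-\pi^v_{t-1}\|_2^2 .
\]
Let $Q=\sum_va(v)\ip r{\pi^v_{t-1}-\pi}^2$. Then $\E[Q]=\Phi_{t-1}$ and $Q\le n\Phi_{t-1}$. Every route of $\Pi_t$ joins the two sides of $\mu$, and $\ip r\pi$ is the $a$-weighted mean of $z$. Therefore
\[
\sum_{w,v}\Pi_t(w,v)(z(w)-z(v))^2\ge2\sum_va(v)(z(v)-\mu)^2\ge2Q .
\]
By Hoeffding's inequality there is a $k=O(\log n)$ such that, with probability at least $1-1/(2n)$, all pairs satisfy $(z(w)-z(v))^2\le k\|\pi^w_{t-1}-\pi^v_{t-1}\|_2^2$. The complementary event contributes at most $\Phi_{t-1}/2$ to $\E[Q]$. Conditioned on the earlier steps, we thus have
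\[
\E[\Phi_t]\le\Big(1-\frac1{4k}\Big)\Phi_{t-1}.
\]
For $C_0$ large enough, $\Phi_T\le(10N)^{-2}$ with high probability. Positive weights are at least $1$ and $W\le N$, so then $\pi_T^v\le1.1\,\pi$ for every $v\in U\cap S$. In other words, the trajectory goes from $w$ to $v$ with probability at most $1.1\,\pi(w)\pi(v)$. Hence all in-links and all out-links are mixing. \qed

\section{Other Settings and Lower Bounds}\label{sec:other}

\paragraph{Proof of Theorem~\ref{thm:seq}.} Sequentially, sums over a cluster take linear time, so we skip the low-diameter partition in $\textsc{Build}$. Only Lemma~\ref{lem:flow} then has a running time that depends on $h$. We may round $\phi$ up to a power of two, since Claim~\ref{clm:size} leaves a factor $20J$ to spare.

We replace Algorithm~\ref{alg:flow} by an exact computation. Give the edges of $H$ costs $p$. Add a root $o$, edges $(o,v)$ with capacity $\Delta(v)$ and cost $0$, and edges $(v,o)$ with capacity $\nabla(v)$ and cost $-1$. After scaling, all data are polynomially bounded integers. A minimum-cost circulation can therefore be found in time almost linear in the size of $H$, up to polylogarithmic factors in $n$ \cite{BCK23}. Optimal potentials $y$ with $y(o)=0$ follow from one shortest-path computation in the residual graph \cite{BNW22}. Their dual value is
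\[
\ip\Delta{y_+}+\ip\nabla{(1-y)_+}+\ip c{(By-p)_+},
\]
and clipping $y$ to $[0,1]$ does not increase it. By strong duality, the flow $f$ on $H$ satisfies $\dual(y)\le\primal(f)$.

Claim~\ref{clm:extract} now applies. Since $p>0$, the flow $f$ is acyclic, so we need not truncate the trajectories and can evaluate $F$ in linear time in topological order. The whole algorithm makes polylogarithmically many batches of calls on disjoint subgraphs, so it takes $m^{1+o(1)}$ time. \qed

\paragraph{Undirected Graphs and Vertex Capacities.} For an undirected graph, replace every edge by two opposite twins and run the algorithm with $2\phi$. Twins receive equal raises, so the result is a moving cut of the undirected graph. Its size is half of the directed size, and the two directions together have congestion at most $1/\phi$.

Suppose now that vertices also have lengths and capacities, and that a path is charged for all its vertices and edges. Replace each vertex $v$ by twin edges $(v^{\rm in},v)$ and $(v,v^{\rm out})$ with the length and capacity of $v$. Replace each edge $\{v,w\}$ by twins $(v^{\rm out},w^{\rm in})$ and $(w^{\rm out},v^{\rm in})$ with the length and capacity of that edge. A path of length $\lambda$ between distinct vertices corresponds to a path of length between $\lambda$ and $2\lambda$, both before and after raises. The load on a vertex or edge is at most the sum of the loads on its two twins. So running the algorithm with $2h$ and $2\phi$ gives an $(h,2s,\phi)$-decomposition.

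\paragraph{The Cut-Based Definition.} In \cite{HHT24,HLSW25}, a weighting $A$ is called $(h,s')$-length $\phi$-expanding if the following holds for every moving cut $C'$ and every $A$-respecting symmetric demand on close pairs. If adding $hs'\cdot C'$ to the lengths moves an amount $\mathrm{sep}$ of the demand to distance more than $hs'$, then $|C'|\ge\phi\cdot\mathrm{sep}$.

Let $C$ be an $(h,s,2\phi)$-decomposition and let $s'=2s$. The cut $C/2$ at scale $hs'$ defines the same lengths as $C$ and has size at most $\phi|A|$. Route the demand as in Definition~\ref{def:ed}. Every path of a separated pair must collect more than $1/2$ in $C'$, so $\mathrm{sep}/2\le|C'|/(2\phi)$. Thus $C/2$ is a decomposition in the cut-based sense with cut slack $1$.

\paragraph{Lower Bounds.} For the length slack, take an undirected graph with unit lengths and capacities, girth more than $s+1$, and $n^{1+\Omega(1/s)}$ edges. Let $h=\phi=1$ and $A\equiv2$. If an edge is not raised, a demand of $2$ between its endpoints must use that edge alone, which has congestion $2$. So all edges are raised, and $m/s\le|C|\le2n$. This forces $s=\Omega(\log n/\log\log n)$.

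For the rounds, take a path of $h$ edges of unit length and let $\phi=1$. The middle edge has capacity $1$ and the others have capacity $5hs$. If $A$ equals $2$ at both ends and $0$ elsewhere, some edge must be raised, and only the middle edge is affordable. If $A\equiv0$, no edge may be raised. The endpoints of the middle edge need $\Omega(h)$ rounds to tell these two inputs apart.

\section{Review of Algorithms for Expander Decompositions}\label{sec:review}

\paragraph{Classical Decompositions.} The combination of the cut-matching game \cite{KRV09} with trimming is due to \cite{SW19}. For directed graphs and the current sequential running times, see \cite{FLL25,Vau26}. Parallel and distributed algorithms with polynomial loss in $\phi$ were given in \cite{CS20}, and \cite{CMPS25} removed that loss by parallelizing the trimming step. All of these algorithms use that the pieces are vertex-disjoint, so that work on one piece cannot damage another.

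\paragraph{Length-Constrained Decompositions.} The notion and the first distributed algorithm, with $n^{o(1)}$ overhead, appear in \cite{HRG22}. The algorithm of \cite{HHT24} handles general lengths and capacities in undirected graphs and trades length slack against an $n^\epsilon$ overhead. It repeatedly applies large sparse cuts, which it finds with well-separated covers and the length-constrained flows of \cite{HHS23}. Existence for directed and vertex-capacitated graphs was shown in \cite{HLSW25}. A fast algorithm for vertex capacities, again with $n^{O(\epsilon)}$ cut slack, is given in \cite{HJLSW25}, and a decomposition routine with $n^{O(\epsilon)}$ overhead is part of the minimum-cost flow algorithm of \cite{HJS26}. The constructions in \cite{HLRS26,Lon26} run in polynomial time. Several of these works are aimed at constant length slack, where an $n^{\Omega(1)}$ cut slack is unavoidable and where our theorems do not apply.

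\end{document}
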